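# On the Weil representation and Howe duality for a pair of odd orthogonal groups in characteristic two

Claude

*Autonomous unpublished manuscript*

**Abstract.** The dual pair $(\mathrm{Mp}(2m),\mathrm O(2n+1))$ does not exist over a local field of characteristic 2. We show that its place is taken by a pair of odd orthogonal groups $(\mathrm{SO}(2m+1),\mathrm{SO}(2n+1))$, which has no counterpart in other characteristics. We construct a Weil representation of this pair, and prove Howe duality and the conservation relation for all irreducible representations in all ranks. For $m=n$ the correspondence is an involution on the irreducible representations of the two forms of $\mathrm{SO}(2m+1)$. Over a global field, the lift of a cuspidal representation is non-zero whenever its partial standard $L$-function does not vanish at the center.

## 1. Introduction

Let $F$ be a non-archimedean local field and $\omega$ the Weil representation of a dual pair $(G,G')$ over $F$. The Howe duality conjecture says that the condition $\mathrm{Hom}_{G\times G'}(\omega,\pi\otimes\sigma)\neq0$ matches irreducible representations one-to-one, with multiplicity one.

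In odd residual characteristic, Howe and Waldspurger proved it with lattice models ([MVW], [Wa]). Takeda [T] returned to Weil's Heisenberg group [W], whose definition involves no division by 2. He built a lattice model in even residual characteristic and settled some cases for $(\mathrm O(2n),\mathrm{Sp}(2n))$. For $F$ of characteristic different from 2, the conjecture is now a theorem of Mínguez [Mi], Gan–Takeda [GT] and Gan–Sun [GSu]. The conservation relation was proved by Sun–Zhu [SZ], and Droschl [D] has given new proofs of both results.

The theorems for type I pairs all exclude characteristic 2. For the pair $(\mathrm{Mp}(2m),\mathrm O(2n+1))$, which underlies the Shimura–Waldspurger correspondence [GSa], the obstruction is a real one. The symplectic group has no non-trivial double cover, and the bilinear form of an odd-dimensional quadratic space is degenerate. In this paper we find what replaces this pair and prove the basic theorems about it.

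From now on $F$ has characteristic 2, and $\psi$ is a non-trivial additive character which is trivial on the subfield $F_0$ of squares. By a *space of rank $m$* we mean a symplectic space $W$ of dimension $2m$ together with a function $\nu=\psi\circ q$, where $q$ is a quadratic form whose polar form is the symplectic form. Only $\nu$, and not $q$, is part of the structure. Put
$$G(W)=\{g\in \mathrm{Sp}(W):\nu\circ g=\nu\}.$$
This is the group of $F$-points of a form of $\mathrm{SO}(2m+1)$, embedded in $\mathrm{Sp}(W)$ by the special isogeny. For $m\geq1$ there are two spaces $W_m^\pm$, which give the split and the non-split form. We put $W_0^+=0$; there is no $W_0^-$.

**Theorem 1.1.** *Let $W,W'$ be non-zero spaces. Both $\mathrm{Sp}(W)$ and $\mathrm{Sp}(W')$ act on the Heisenberg group of $W\otimes W'$. The commutant of $G(W)$ in $\mathrm{Sp}(W')$ is $G(W')$, and vice versa. The Heisenberg representation carries a smooth representation $\omega_{W,W'}$ of $G(W)\times G(W')$, symmetric in $W$ and $W'$.*

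For an irreducible representation $\pi$ of $G(W)$, put $\Theta_{W'}(\pi)=(\omega_{W,W'}\otimes\pi^\vee)_{G(W)}$.

**Theorem 1.2 (Main Theorem).** *The representation $\Theta_{W'}(\pi)$ has finite length. If it is non-zero, its maximal semisimple quotient $\theta_{W'}(\pi)$ is irreducible. If $\theta_{W'}(\pi)\cong\theta_{W'}(\pi_1)\ne0$, then $\pi\cong\pi_1$.*

Let $n^\pm(\pi)$ be the least $n$ such that $\Theta_{W_n^\pm}(\pi)\neq0$.

**Theorem 1.3.** *If $W$ has rank $m$, then $n^+(\pi)+n^-(\pi)=2m+1$.*

The two members of our pair are groups of the same kind, so in equal rank the correspondence can be iterated.

**Theorem 1.4.** *Let $m\ge1$. Each $\pi$ in $\mathrm{Irr}\,G(W_m^+)\sqcup\mathrm{Irr}\,G(W_m^-)$ has a non-zero lift $\theta(\pi)$ to exactly one of the two groups $G(W_m^\pm)$. The map $\theta$ is an involution of this set. It fixes the trivial representation of the split group and exchanges the two Steinberg representations.*

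**Theorem 1.5.** *Let $K$ be a global field of characteristic 2, let $W$ be a space of rank $m\geq1$ over $K$, and let $\pi$ be an irreducible cuspidal representation of $G(W)(\mathbb A)$. Let $S$ be a finite set of places outside which $G(W)$ and $\pi$ are unramified. Assume that the standard $L$-function satisfies $L^S(\frac12,\pi)\ne0$. Then there is a unique space $W'$ of rank $m$ over $K$ such that $\theta(\pi_v)$ is a representation of $G(W'_v)$ for every $v$. The global theta lift of $\pi$ to $G(W')$ is non-zero.*

The Weil representation in characteristic 2 has been studied in [W], [GL] and [GH], and Blasco [Bl] studied dual pairs in Weil's pseudosymplectic group. Our two actions commute only after the center $F$ of the Heisenberg group is pushed out along $\psi$, and we have not found this pair in the literature. In the language of Bak [B], $G(W)$ is the unitary group for the form parameter $F_0$. The pair exists because $F_0$ is its own annihilator under $\psi$.

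The proof of Theorem 1.2 follows the strategy of [GT] and [GSu]. It needs analogues of results of Kudla [Ku], Rallis [R] and Kudla–Rallis ([KR1], [KR3]), which we prove here. In particular, the structure of the degenerate principal series is obtained from a short dimension count, and it yields both inequalities in Theorem 1.3. Theorem 1.5 uses the doubling method [GPR] and the regularization of [KR2].

In view of [GSa], we expect that $\theta$ moves $\pi$ to the other form exactly when the root number of $\pi$ is $-1$. We do not prove this, nor a converse to Theorem 1.5.

Section 2 treats the groups, Section 3 the Weil representation, Section 4 its Jacquet modules, and Section 5 the degenerate principal series. Section 6 contains two key lemmas. The main theorem is proved in Section 7, Theorems 1.3 and 1.4 in Section 8, and Theorem 1.5 in Section 9.

### Notations

Representations are smooth and complex. Parabolic induction and Jacquet functors are normalized. We write $\mathcal S(X)$ for the locally constant compactly supported functions on $X$, and $\langle\,,\rangle$ for every symplectic or polar form. We freely use the localization principle, the geometric lemma, second adjointness and the Bernstein center ([BZ1], [BZ2], [BD]). These hold in every characteristic.

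An example of $\psi$ is $a\mapsto(-1)^{\mathrm{tr}\,\mathrm{Res}(a\,d\varpi)}$, with $\varpi$ a uniformizer. The annihilator of $F_0$ under $(c,a)\mapsto\psi(ca)$ is a proper $F_0$-subspace containing $F_0$, and $[F:F_0]=2$. Hence
$$c\mapsto\big(a\mapsto\psi(ca^2)\big)\ \text{ identifies } F/F_0 \text{ with the Pontryagin dual of } F.\tag{1.6}$$

## 2. On odd orthogonal groups

By (1.6), a quadratic form killed by $\psi$ is the square of a linear form. So $\nu$ determines $q$ up to such a square. Put
$$V=W\oplus Fr,\qquad Q(w+ar)=q(w)+a^2 .$$
The polar form of $Q$ has radical $Fr$, and $(V,Q)$ does not depend on the choice of $q$. For $g\in G(W)$ we have $q\circ g+q=\lambda_g^2$ with $\lambda_g$ linear. Letting $g$ act on $V$ by $w+ar\mapsto gw+(a+\lambda_g(w))r$ identifies $G(W)$ with $\mathrm O(V)=\mathrm{SO}(V)(F)$.

**Lemma 2.1.** *A linear bijection $f:U\to U_1$ between subspaces of $W$ which preserves $\nu$ extends to an element of $G(W)$.*

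*Proof.* Write $q\circ f+q=\lambda^2$ on $U$. Then $w\mapsto f(w)+\lambda(w)r$ is an isometry between subspaces of $V$ that meet the radical trivially. Such an isometry extends to $V$ by Witt's theorem [EKM, Theorem 8.3]. ∎

Call $X\subseteq W$ *isotropic* if $\nu|_X=1$. These subspaces correspond to the totally singular subspaces of $V$. Given one, of dimension $k$, we can write $W=X\oplus W_0\oplus Y$ with $Y$ isotropic and dual to $X$, and we then choose $q$ to vanish on $X$ and $Y$. The stabilizer of $X$ is a parabolic subgroup
$$P_k=(\mathrm{GL}(X)\times G(W_0))N,\qquad \delta_{P_k}=|\det|^{2m-k}.$$
We write $\mathrm{Jac}_k$ for its Jacquet functor and $\tau\rtimes\pi$ for induction from it. For the opposite parabolic, the Jacquet functor is $\mathrm{Jac}_k$ twisted by $a\mapsto{}^ta^{-1}$ on $\mathrm{GL}_k$.

Quadratic forms over $F$ in five variables are isotropic. Spaces of rank 1 are classified by quaternion algebras, through the even Clifford algebra of $V$. This gives the list $W_m^\pm$. The sign is multiplicative in orthogonal sums, because the diagonal of $W\oplus W$ is isotropic. The Witt index of $W_m^+$ is $m$, and that of $W_m^-$ is $m-1$.

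The group $G(W)$ is generated by the reflections $s_v(z)=z+Q(v)^{-1}\langle z,v\rangle v$. There is a continuous spinor norm $\mathrm{sn}:G(W)\to F^\times/F^{\times2}$ with $\mathrm{sn}(s_v)=Q(v)$; see [Kn]. It is compatible with orthogonal sums of spaces and equals $\det$ on $\mathrm{GL}(X)$.

**Lemma 2.2.** *A character of $G(W\oplus W_1^+)$ which is trivial on the torus $\mathrm{GL}_1\subset G(W_1^+)$ is trivial.*

*Proof.* By Witt's theorem, every reflection is conjugate into $G(W_1^+)\cong\mathrm{PGL}_2(F)$. A character of $\mathrm{PGL}_2(F)$ which is trivial on the split torus is trivial. ∎

**Proposition 2.3.** *Every irreducible representation of $G(W)$ is self-dual.*

*Proof.* We show that each $g$ is conjugate to $g^{-1}$ in $G(W)$. By the Gelfand–Kazhdan criterion [BZ1, Theorems 6.13 and 6.15], every conjugation-invariant distribution is then invariant under inversion, and we apply this to characters.

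View $W$ as an $F[T,T^{-1}]$-module through $g$, and let $a\mapsto\bar a$ be given by $T\mapsto T^{-1}$. For $a=\sum c_iT^i$ we have
$$\nu(aw)=\prod_i\nu(c_iw)\prod_{i<j}\psi\big(c_ic_j\langle w,T^{j-i}w\rangle\big).$$
Since $\langle w,T^{l}w\rangle=\langle w,T^{-l}w\rangle$, this gives $\nu(\bar aw)=\nu(aw)$. So if $W$ is cyclic with generator $w$, the map $aw\mapsto\bar aw$ lies in $G(W)$ and conjugates $g$ to $g^{-1}$.

In general we may assume that $W$ is orthogonally indecomposable and not cyclic. Let $p$ be an irreducible factor of the minimal polynomial, occurring to the power $e$. Choose $w_1$ with annihilator $f=p^e$. Choose $w_2$, in the primary component of the reciprocal polynomial of $p$, with $\langle p^{e-1}w_1,w_2\rangle\neq0$. The modules generated by $w_1$ and $w_2$ are then perfectly paired.

If $p$ were not self-reciprocal, their sum would be cyclic and non-degenerate. So $p$ is self-reciprocal. Put $A=F[T]/(f)$. Each $Aw_i$ is degenerate, hence orthogonal to its own socle. It follows that $Aw_1+Aw_2$ is a direct sum and is non-degenerate, so it equals $W$.

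Let $d=\deg f$, and let $\ell(a)$ be the coefficient of $T^{d-1}$ in the remainder of $a$ modulo $f$. The form $(a,b)\mapsto\ell(ab)$ on $A$ is non-degenerate. After multiplying $w_2$ by a unit of $A$, we may therefore assume $\langle aw_1,w_2\rangle=\ell(a)$. Since $f(0)=1$, we have $\ell(T^{-1})=1$. Checking on $1,T,\dots,T^{d-1}$ gives $\ell(T^{d-2}\bar a)=\ell(a)$. Hence
$$aw_1+bw_2\mapsto\bar aw_1+T^{2-d}\,\bar bw_2$$
preserves the pairing between the two summands. It preserves $\nu$ on each summand, so it lies in $G(W)$. It conjugates $g$ to $g^{-1}$. ∎

## 3. The Heisenberg group and the Weil representation

Let $W,W'$ be spaces of ranks $m,n$, and put $G=G(W)$ and $G'=G(W')$. Choose $q$ and $q'$, and a bilinear form $b$ on $W$ with $b(w,w)=q(w)$. Let $\beta=b\otimes\langle\,,\rangle$ on $W\otimes W'$. Define $H=(W\otimes W')\times\{\pm1\}$, with product
$$(z_1,c_1)(z_2,c_2)=\big(z_1+z_2,\ c_1c_2\,\psi(\beta(z_1,z_2))\big).$$
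This is a Heisenberg group as in [W] and [T], with its center pushed out along $\psi$. It has a unique irreducible representation $\mathscr S$ on which $-1$ acts by $-1$.

The elements $e(w,w')=(w\otimes w',1)$ satisfy
$$\begin{aligned}
e(aw,w')&=e(w,aw'),\\
e(w_1,w')\,e(w_2,w')&=e(w_1+w_2,w'),\\
e(w,w_1')\,e(w,w_2')&=\psi\big(q(w)\langle w'_1,w'_2\rangle\big)\,e(w,w_1'+w_2'),\\
[e(w_1,w_1'),e(w_2,w_2')]&=\psi\big(\langle w_1,w_2\rangle\langle w_1',w_2'\rangle\big).
\end{aligned}\tag{3.1}$$
These relations present $H$ as a central extension by $\{\pm1\}$, since modulo the center they present the tensor product. The elements
$$e'(w',w)=\psi\big(q(w)q'(w')\big)\,e(w,w')$$
satisfy the same relations with the roles of $W$ and $W'$ exchanged. So we get actions of $h\in\mathrm{Sp}(W')$ and $g\in\mathrm{Sp}(W)$ on $H$ by setting
$$h\cdot e(w,w')=e(w,hw'),\qquad g\cdot e'(w',w)=e'(w',gw).$$

**Lemma 3.2.** *The actions of $G$ and $G'$ commute. If $W$ and $W'$ are non-zero, then $G'$ is the commutant of $G$ in $\mathrm{Sp}(W')$, and vice versa.*

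*Proof.* Put $\delta_g=q\circ g+q$ and $\delta_h=q'\circ h+q'$. Then $g\cdot e(w,w')=\psi(\delta_g(w)q'(w'))\,e(gw,w')$. So $g$ and $h$ commute if and only if
$$\psi\big(\delta_g(w)\delta_h(w')\big)=1\quad\text{for all }w,w'.$$
This holds for $g\in G$ and $h\in G'$, since both factors are then squares. For a reflection $g=s_{w+ar}$ with $w\neq0$ and $a\ne0$, the function $\delta_g$ takes every value in $F_0$. If $h$ commutes with this $g$, then $\delta_h$ takes values in $F_0$ by (1.6), so $h\in G'$. ∎

Thus our pair sits midway between the classical pairs $(\mathrm O(q),\mathrm{Sp}(W'))$ and $(\mathrm{Sp}(W),\mathrm O(q'))$.

Extend $e$ to $V\times W'$ by $e(w+ar,w')=\nu'(aw')e(w,w')$. Then (3.1) holds with $Q$ in place of $q$, and
$$e(r,w')=\nu'(w'),\qquad (g,h)\cdot e(v,w')=e(gv,hw')\quad(g\in G,\ h\in G').$$
This description shows that $H$, with its action of $G\times G'$, does not depend on $q$ and $q'$. For an orthogonal sum in either variable, $H$ is the central product of the corresponding Heisenberg groups.

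Let $W=X\oplus W_0\oplus Y$, where $X$ and $Y$ are dual and the symplectic form vanishes on each. Let $\mathscr S_0$ be the Heisenberg representation for $(W_0,W')$. The *mixed model* is $\mathscr S=\mathcal S(\mathrm{Hom}(X,W'))\otimes\mathscr S_0$. The Heisenberg group of $(W_0,W')$ acts on the values, and
$$e'(w',x)\varphi(u)=\psi(\langle u(x),w'\rangle)\varphi(u),\qquad e'(w',y)\varphi(u)=\varphi(u+\langle\cdot,y\rangle w').\tag{3.3}$$
If $q$ vanishes on $X$ and $Y$, these operators are $e(x,w')$ and $e(y,w')$.

**Proposition 3.4.** *The actions of $G\times G'$ on $H$ lift to smooth representations $\omega_{W,W'}$ on $\mathscr S$ with the following properties.*

1. *$\omega_{W,W'}=\omega_{W',W}$.*
2. *$\omega_{W_1\oplus W_2,W'}$ restricts to $\omega_{W_1,W'}\otimes\omega_{W_2,W'}$ on $G(W_1)\times G(W_2)\times G'$.*
3. *If $W=X\oplus Y$ with $X,Y$ isotropic, then $\omega(a,h)\varphi(u)=|\det a|^n\varphi(h^{-1}ua)$ for $a\in \mathrm{GL}(X)$ and $h\in G'$. Moreover, $G\times G'$ preserves the bilinear form $\int\varphi_1\varphi_2\,du$.*

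*Proof.* Taking $W_0=0$ in (3.3) shows that $\mathscr S$ has a real form. So each $g\in\mathrm{Sp}(W)$ is implemented by a real orthogonal operator, unique up to sign. This defines a double cover of $\mathrm{Sp}(W)$.

Let $\varphi^0$ be the characteristic function of a lattice. Its stabilizer in $H$ is a compact open lift of a self-dual lattice, and it fixes only the line through $\varphi^0$. A small compact open subgroup of $\mathrm{Sp}(W)$ preserves this stabilizer. As in the lattice model [T, §3], that subgroup lifts to operators fixing $\varphi^0$, and these act smoothly. So the double cover is a topological one.

By Moore's theorem [Mo], topological central extensions of $\mathrm{Sp}(W)$ by $\{\pm1\}$ are classified by the homomorphisms from the group of roots of unity in $F$ to $\{\pm1\}$. That group has odd order, so the cover splits. We obtain a smooth lifting $\Omega$ of $\mathrm{Sp}(W)$, depending on $q'$. It is unique because $\mathrm{Sp}(W)$ is perfect. By uniqueness, it is compatible with orthogonal sums in both variables.

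In the model (3.3) with $W_0=0$, it follows that
$$\Omega(a)\varphi(u)=\chi_{q'}(\det a)\,|\det a|^n\varphi(ua)\qquad(a\in\mathrm{GL}(X)).$$
Here $\chi_{q'}$ is a quadratic character, independent of $W$ and multiplicative in $q'$.

Suppose that $q'$ is hyperbolic, with $W'=X'\oplus Y'$. In the model $\mathcal S(\mathrm{Hom}(X',W))$, the group $\mathrm{Sp}(W)$ acts linearly. The functional $\varphi\mapsto\varphi(0)$ of the first model is the unique one, up to a scalar, that is invariant under $e'(W',X)$. In the second model it therefore becomes integration over $\mathrm{Hom}(X',X)$. The group $\mathrm{GL}(X)$ multiplies this integral by positive numbers. Hence $\chi_{q'}=1$ in this case.

Now put $\omega(g)=\chi_{q'}(\mathrm{sn}\,g)\,\Omega(g)$ for $g\in G$, and define $\omega(h)$ for $h\in G'$ symmetrically. By what we have shown, (1)–(3) hold for adapted choices of $q$ and $q'$.

It remains to see that the choices do not matter and that $\omega(g)$ commutes with $\omega(h)$. By (2) we may replace $W$ by $W\oplus W_1^+$. Two choices of $q'$ give liftings of $G$ that differ by a character. Also, for fixed $h$, the commutator $g\mapsto[\omega(g),\omega(h)]$ is a character. Both characters are trivial on $\mathrm{GL}_1$ by (2) and (3), so they are trivial by Lemma 2.2. Independence of $q$ follows by symmetry. ∎

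This proves Theorem 1.1.

## 4. Jacquet modules of the Weil representation

Let $W=X\oplus W_0\oplus Y$ with $X,Y$ isotropic of dimension $k$, and put $V_0=W_0\oplus Fr$. The unipotent radical $N$ is generated by the Eichler transformations
$$E_{x,v}(z)=z+\langle z,x\rangle v+\langle z,v\rangle x+Q(v)\langle z,x\rangle x\qquad(x\in X,\ v\in X\oplus V_0).$$

**Lemma 4.1.** *For $v=x_1+v_0$ with $x_1\in X$ and $v_0\in V_0$, we have in the mixed model*
$$\omega(E_{x,v})\varphi(u)=\psi\big(\langle u(x_1),u(x)\rangle\big)\,e(v_0,u(x))\,\varphi(u).$$
*In particular, $E_{x,ar}$ acts by multiplication by $\nu'(a\,u(x))$.*

*Proof.* Fix $x$ and call the right-hand operator $T_v$. Both $T_v$ and $E_{x,v}$ are additive in $v$. We check that $T_v\,e(z,w')\,T_v^{-1}=e(E_{x,v}z,w')$.

For $z\in X\oplus V_0$, all the operators act pointwise in $u$. Conjugation produces the factor $\psi(\langle v,z\rangle\langle u(x),w'\rangle)$, which is the operator $e(\langle z,v\rangle x,w')$.

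Let $z=y\in Y$ and $c=\langle x,y\rangle$. For $v\in V_0$, the relations (3.1) give
$$e(v,u(x))\,e(v,u(x)+cw')^{-1}=\psi\big(cQ(v)\langle u(x),w'\rangle\big)\,e(cv,w').$$
So the conjugate of $e(y,w')$ is $e(y+cv+cQ(v)x,w')$. For $v\in X$, the extra factor is $\psi(\langle u(cv+\langle y,v\rangle x),w'\rangle)$. In both cases this is what we claimed.

Hence $\omega(E_{x,v})=\kappa(v)T_v$ for a continuous character $\kappa$. Conjugation by a scalar $t\in\mathrm{GL}(X)$ replaces $v$ by $t^2x_1+tv_0$ in both $E_{x,v}$ and $T_v$. Letting $t\to0$ gives $\kappa=1$. ∎

Keep the signs of $W$ and $W'$ fixed, and write $G_m$, $G'_n$ and $\omega_{m,n}$ as the ranks vary. We put $\omega_{m,n}=0$ if one of the two spaces does not exist. The following is the analogue of Kudla's filtration [Ku].

**Proposition 4.2.** *The module $\mathrm{Jac}_k(\omega_{m,n})$ has a filtration with successive quotients $J_0,J_1,\dots$, starting from the top. The index $j$ runs up to the minimum of $k$ and the Witt index of $W'$, and*
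$$J_j=\mathrm{Ind}_{Q_j\times G_{m-k}\times P'_j}^{\mathrm{GL}_k\times G_{m-k}\times G'_n}\Big(|{\det}_{k-j}|^{\,n-m+\frac{k-j}2}\otimes\mathcal S(\mathrm{GL}_j)\otimes\omega_{m-k,n-j}\Big).$$
*Here $Q_j\subseteq \mathrm{GL}_k$ is the stabilizer of a subspace of dimension $k-j$. The two copies of $\mathrm{GL}_j$ act on $\mathcal S(\mathrm{GL}_j)$ by left and right translation.*

*Proof.* The group $N$ acts pointwise in $u$. Because of the elements $E_{x,ar}$, the fiber at $u$ has no coinvariants unless $X'=u(X)$ is isotropic. Filter the remaining $u$ by their rank $j$. By Lemma 2.1, those of rank $j$ form one orbit under $\mathrm{GL}(X)\times G'$.

Fix such a $u$, and take $q'$ to vanish on $X'$. By Lemma 4.1, $N$ acts on the fiber $\mathscr S_0$ through the operators $e'(x',w_0)$ with $x'\in X'$ and $w_0\in W_0$. In the mixed model of $\mathscr S_0$ attached to $X'$, the coinvariants are given by evaluation at $0$. So they form $\omega_{m-k,n-j}$, on which $\mathrm{GL}(X')$ acts by $|\det|^{m-k}$ and the unipotent radical of $P_j'$ acts trivially.

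The stabilizer of $u$ consists of the pairs $(a,h)$ with $hu=ua$. Let $a_1$ and $a_2$ be the actions of $a$ on $\ker u$ and on $X/\ker u\cong X'$. The stabilizer acts on the coinvariants of the fiber by $|\det a|^n|\det a_2|^{m-k}\,\omega_{m-k,n-j}$.

The $j$-th piece is compactly induced from this representation. To normalize, we divide by
$$|\det a|^{m-k/2}\cdot|\det a_1|^{j/2}|\det a_2|^{-(k-j)/2}\cdot|\det a_2|^{n-j/2}.$$
This leaves the exponent $n-m+\frac{k-j}2$ on $a_1$ and the exponent $0$ on $a_2$. ∎

With the roles of $W$ and $W'$ exchanged, the quotient $J_0$ gives a $G$-equivariant surjection $\omega_{m,n+1}\to\omega_{m,n}$. So a non-zero lift stays non-zero as $n$ increases.

## 5. Degenerate principal series

Write $W_k^+=X\oplus Y$, and let $I_k(s)$ be the representation of $G(W_k^+)$ induced from the character $|\det|^s$ of $P_k$. For $W'=W_n^\epsilon$, put
$$R_k(n,\epsilon)=(\omega_{W_k^+,W'})_{G'}.$$
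We set $R_k(n,\epsilon)=0$ if $W_n^\epsilon$ does not exist. A basis $x_1,\dots,x_k$ of $X$ identifies the Weil representation with $\mathcal S(W'^k)$. The function $f_\varphi(g)=\omega(g)\varphi(0)$ lies in $I_k(n-\frac k2)$.

For $j\leq k$, let $N_j$ be the abelian group generated by the $E_{x_i,bx_l}$ with $i<l\le j$ and the $E_{x_i,ar}$ with $i\le j$. By (1.6), its dual is $\mathcal N_j=F^{j(j-1)/2}\times(F/F_0)^j$. By Lemma 4.1, it acts at the point $u$ through the character
$$\mu_j(u)=\big((\langle u_i,u_l\rangle)_{i<l\le j},\ (q'(u_i)\bmod F_0)_{i\le j}\big).$$
Let $w_j$ exchange $x_1,\dots,x_j$ with the dual basis vectors in $Y$. It acts by a multiple of a partial Fourier transform. So for some $c\ne0$,
$$f_\varphi(w_j\,b)=c\int_{W'^j}\varphi(u,0)\,\mu_j(u)(b)\,du\qquad(b\in N_j).\tag{5.1}$$

**Proposition 5.2.** *The map $\varphi\mapsto f_\varphi$ embeds $R_k(n,\epsilon)$ in $I_k(n-\frac k2)$.*

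*Proof.* We follow Rallis [R]. Let $U_j\subset W'^j$ be the set of linearly independent tuples. By Lemma 2.1, the fibers of $\mu_j$ on $U_j$ are $G'$-orbits. The map $\mu_j$ is polynomial over the local field $F_0$, and its differential at $u$ is
$$\xi\mapsto\big(\langle \xi_i,u_l\rangle+\langle u_i,\xi_l\rangle,\ \langle u_i,\xi_i\rangle\bmod F_0\big).$$
This is surjective for $u\in U_j$, since the numbers $\langle\xi_i,u_l\rangle$ can be prescribed freely. So each fiber carries a $G'$-invariant measure, and the push-forward of a test function on $U_j$ is locally constant and is given by its fiber integrals.

Suppose that $f_\varphi=0$ and that $\varphi$ vanishes on tuples of rank less than $j$. Then $\varphi(\cdot,0)\in\mathcal S(U_j)$. By (5.1), the Fourier transform of its push-forward is zero. So all its orbital integrals vanish. The same holds for every $\mathrm{GL}(X)$-translate of $\varphi$.

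By localization, the restriction of $\varphi$ to the tuples of rank $j$ is zero in the $G'$-coinvariants. We can therefore subtract from $\varphi$ a sum of functions $\omega(h)\varphi_1-\varphi_1$ so that it vanishes in rank at most $j$. This does not change $f_\varphi$. By induction on $j$, the image of $\varphi$ in $R_k(n,\epsilon)$ is zero. ∎

**Proposition 5.3.** *If $k\geq2n$, then $R_k(n,\epsilon)$ is self-dual. Hence it is a quotient of $I_k(\frac k2-n)$.*

*Proof.* As in [Li], consider
$$B(\varphi_1,\varphi_2)=\int_{G'}\int_{W'^k}\varphi_1(h^{-1}u)\varphi_2(u)\,du\,dh .$$
Take a Cartan double coset whose torus element has eigenvalues $a_i^{\pm1}$ with $|a_i|\geq1$. On it the inner integral is $O(\prod|a_i|^{-k})$, and its volume is $O(\prod|a_i|^{2n-1})$. So $B$ converges absolutely. It is a symmetric invariant form on the admissible representation $R_k(n,\epsilon)$.

Let $\varphi$ be in the radical of $B$. The group $G'$ acts properly on the open set of tuples spanning $W'$. So $\int_{G'}\varphi(h^{-1}u)\,dh$ is locally constant there, and it must vanish. Almost every $u\in W'^{2n}$ is a basis of $W'$, so $\int_{W'^{2n}}\varphi(u,0)\,du=0$. That is, $f_\varphi(w_{2n})=0$.

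The radical is stable under $G(W_k^+)$, so $f_\varphi=0$. By Proposition 5.2, $B$ is non-degenerate on $R_k(n,\epsilon)$. Dualizing that proposition gives the last assertion. ∎

**Lemma 5.4.** *For $k\ge1$, the representation $\omega_{W_k^+,W_k^-}$ has no non-zero $G(W_k^+)$-invariant functional.*

*Proof.* Such a functional would give a non-zero $\mathrm{GL}_k$-map $J_j\to|\det|^{-k/2}$ for some $j\le k-1$. By second adjointness, the characters $|\det|^{(k-j)/2}$ and $|\det|^{-(k-j)/2}$ of $\mathrm{GL}_{k-j}$ would be equal, which is false. ∎

**Theorem 5.5.** *For all $k\geq0$, $n\in\mathbb Z$ and $\epsilon=\pm$, there is an exact sequence*
$$0\to R_k(n,\epsilon)\to I_k(n-\tfrac k2)\to R_k(k-n,-\epsilon)^\vee\to0 .$$
*For even $k\geq2$, the representation $I_k(0)$ is the direct sum of the two irreducible representations $R_k(\frac k2,\pm)$.*

*Proof.* For $k=0$, exactly one of the two outer terms is non-zero, and the claim is clear. Let $k\geq1$ and put $n'=k-n$.

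The first map is injective and the second is surjective, by Proposition 5.2 and its dual. Their composite is an invariant pairing of $R_k(n,\epsilon)$ with $R_k(n',-\epsilon)$. If both are non-zero, this pairing gives an invariant functional on the Weil representation for $W_n^\epsilon\oplus W_{n'}^{-\epsilon}=W_k^-$. So it vanishes by Lemma 5.4, and the sequence is a complex.

Suppose $n=n'$. The representation $I_k(0)$ is unitary. By the geometric lemma, $\mathrm{Jac}_kI_k(0)$ has $k+1$ pieces, with central characters $|\cdot|^{-j(k-j)}$ for $0\le j\le k$. The pieces with $j=0$ and $j=k$ are one-dimensional. So $\dim\mathrm{End}\,I_k(0)\le2$, and $I_k(0)$ has length at most 2. Both outer terms are non-zero, so they are irreducible and the sequence is exact. The invariant bilinear form on $I_k(0)$ comes from its unitary structure, and each $R_k(n,\pm)$ is stable under complex conjugation. So the two orthogonal subrepresentations $R_k(n,\pm)$ are complementary.

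Suppose $n\neq n'$. Let $D(\Pi)$ be the dimension of the Jacquet module of $\Pi$ for a Borel subgroup. It is additive, unchanged by duality, and positive on non-zero subquotients of $I_k(s)$. Also $D(I_k(s))=2^k$. So it suffices to prove
$$D(R_k(n,\epsilon))+D(R_k(n',-\epsilon))=2^k.\tag{5.6}$$

Take $G'$-coinvariants in $0\to J_1\to\mathrm{Jac}_1\omega\to J_0\to0$. We have
$$(J_0)_{G'}=|\cdot|^{\frac12-n'}\otimes R_{k-1}(n,\epsilon),\qquad(J_1)_{G'}=|\cdot|^{\frac12-n}\otimes R_{k-1}(n-1,\epsilon).$$
The operator $\varpi-|\varpi|^{\frac12-n'}$, with $\varpi\in\mathrm{GL}_1$, maps $\mathrm{Jac}_1\omega$ into $J_1$. It acts on $(J_1)_{G'}$ by a non-zero scalar. So the sequence of coinvariants is exact on the left as well, and
$$D(R_k(n,\epsilon))=D(R_{k-1}(n,\epsilon))+D(R_{k-1}(n-1,\epsilon)).$$
The same holds for $(n',-\epsilon)$. Add the two identities and apply the theorem for $k-1$ to the pairs $(n,n'-1)$ and $(n-1,n')$. This gives (5.6). ∎

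## 6. Two key lemmas

Let $W$ have rank $m$. The space $W\oplus W$ is $W_{2m}^+$, with the diagonal as a maximal isotropic subspace. Its group $G^\square$ contains $G\times G$. For $\pi,\pi_1\in\mathrm{Irr}\,G$ and $W'=W_n^\epsilon$, Proposition 3.4 gives
$$\mathrm{Hom}_{G\times G}\big(R_{2m}(n,\epsilon),\pi\otimes\pi_1\big)=\mathrm{Hom}_{G'}\big(\Theta_{W'}(\pi)\otimes\Theta_{W'}(\pi_1),\mathbb C\big).\tag{6.1}$$

For a character $\rho$ of $F^\times$ and an admissible representation $\Pi$ of $G_m$, let $\Pi[\rho]$ be the $\rho$-eigenspace in $\mathrm{Jac}_1\Pi$. It is a representation of $G_{m-1}$. We write $\Pi[\rho^d]$ for the $d$-fold iterate. We call $\rho$ an *exponent* of $\Pi$ if $\Pi[\rho]\neq0$.

**Lemma 6.2 (First Key Lemma).** *Let $\pi,\pi_1\in\mathrm{Irr}\,G$ and $s\in\mathbb C$.*

1. *Suppose that no character $|\cdot|^{-s-t+\frac12}$ with $t\geq1$ an integer is an exponent of $\pi$. Then $\dim\mathrm{Hom}_{G\times G}(I_{2m}(s),\pi\otimes\pi_1)$ is at most 1, and it is 0 unless $\pi\cong\pi_1$.*
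2. *For every $s$, we have $\mathrm{Hom}_{G\times G}(I_{2m}(s),\pi\otimes\pi)\neq0$.*

*Proof.* A maximal isotropic subspace of $W\oplus W$ meets the two summands in isotropic subspaces $X_1,X_2$ of the same dimension $t$. It is determined by them and by an isomorphism of spaces $X_1^\perp/X_1\to X_2^\perp/X_2$. By Lemma 2.1, the integer $t$ classifies the $G\times G$-orbits.

The stabilizer is the extension of $\mathrm{GL}_t\times\mathrm{GL}_t\times G_{m-t}$ by the two unipotent radicals. It acts on the subspace with determinant $\det a_1\det a_2$. So, as in [KR3], $I_{2m}(s)$ has a filtration with successive quotients
$$I^t=\mathrm{Ind}_{P_t\times P_t}^{G\times G}\big(|\det|^{s+\frac t2}\otimes|\det|^{s+\frac t2}\otimes\mathcal S(G_{m-t})\big).$$
The piece $I^0=\mathcal S(G)$ is a subrepresentation.

Suppose that $I^t$ maps non-trivially to $\pi\otimes\pi_1$ for some $t\geq1$. By second adjointness, $\mathrm{Jac}_t\pi$ contains the character $|\det|^{-s-t/2}$ of $\mathrm{GL}_t$. Then $|\cdot|^{-s-t+1/2}$ is an exponent of $\pi$. Under the hypothesis of (1), restriction to $I^0$ is therefore injective. Now (1) follows from Proposition 2.3.

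For (2), let $A=\mathbb C[z,z^{-1}]$ with $z=|\varpi|^s$, and let $I_A$ be the universal family of the $I_{2m}(s)$. The fiber of the $A$-module $M=(I_A\otimes\pi\otimes\pi)_{G\times G}$ at $s$ is dual to the space in (2). The family $I_A$ has the same filtration. Each irreducible constituent of $\mathrm{Jac}_t\pi\otimes\mathrm{Jac}_t\pi$ contributes at most a cyclic module to $M$. So $M$ is finitely generated.

For all but finitely many $z$, second adjointness and the action of the center of $\mathrm{GL}_t$ show that $\mathrm{Ext}^i(I^t,\pi\otimes\pi)=0$ for all $i$ and all $t\geq1$. For such $z$ the fiber of $M$ is one-dimensional. A finitely generated $A$-module with infinitely many non-zero fibers has all its fibers non-zero. ∎

The next lemma is well known in other characteristics ([GT, §5], [GSu, §3]). We write $\rho^{\times d}$ for the irreducible representation of $\mathrm{GL}_d$ induced from $\rho\otimes\dots\otimes\rho$.

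**Lemma 6.3.** *Let $\rho^2\ne1$ and $\pi\in\mathrm{Irr}\,G$. Let $d=d_\rho(\pi)$ be the largest integer with $\pi[\rho^d]\ne0$. Then $\pi_\rho=\pi[\rho^d]$ is irreducible, and $\pi$ is the unique irreducible subrepresentation of $\rho^{\times d}\rtimes\pi_\rho$.*

*Proof.* By Frobenius reciprocity, $\pi\hookrightarrow\rho^{\times d}\rtimes\tau$ for some irreducible $\tau$. By maximality of $d$, the character $\rho$ is not an exponent of $\tau$.

Consider the direct summand of $\mathrm{Jac}_d(\rho^{\times d}\rtimes\tau)$ on which $\mathrm{GL}_d$ has cuspidal support $(\rho,\dots,\rho)$. By the geometric lemma it is $\rho^{\times d}\otimes\tau$, because every other term involves $\rho^{-1}$ or a Jacquet module of $\tau$. By Frobenius reciprocity, the Jacquet module of every non-zero subrepresentation contains this summand. So the irreducible subrepresentation is unique.

Finally, by second adjointness, the $\rho\otimes\dots\otimes\rho$-eigenspace in the Jacquet module of $\rho^{\times d}$ is $\mathrm{End}(\rho^{\times d})=\mathbb C$. Hence $\pi[\rho^d]\cong\tau$. ∎

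Put $\mathrm{mult}(\pi,\sigma)=\dim\mathrm{Hom}_{G\times G'}(\omega,\pi\otimes\sigma)$.

**Lemma 6.4 (Second Key Lemma).** *Assume that $\rho^2\neq1$ and $\rho\neq|\cdot|^{\frac12\pm(m-n)}$. Let $\pi\in\mathrm{Irr}\,G_m$ and $\sigma\in\mathrm{Irr}\,G'_n$ satisfy $\mathrm{mult}(\pi,\sigma)\ne0$. Then $d_\rho(\pi)=d_\rho(\sigma)$, and*
$$\mathrm{mult}(\pi,\sigma)\le\mathrm{mult}(\pi_\rho,\sigma_\rho).$$

*Proof.* Let $\Pi$ and $\Sigma$ be representations of finite length of $G_{m-1}$ and $G'_n$. Apply Proposition 4.2 with $k=1$. The group $\mathrm{GL}_1$ acts on $J_0$ by $|\cdot|^{n-m+1/2}\neq\rho$. So
$$\mathrm{Hom}(\omega_{m,n},(\rho\rtimes\Pi)\otimes\Sigma)\hookrightarrow\mathrm{Hom}(J_1,\rho\otimes\Pi\otimes\Sigma)=\mathrm{Hom}(\omega_{m-1,n-1},\Pi\otimes\Sigma[\rho]).$$
The equality uses second adjointness and the fact that the largest $\rho$-isotypic quotient of $\mathcal S(\mathrm{GL}_1)$ is $\rho\otimes\rho^{-1}$.

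The difference $n-m$ has not changed, so we can iterate $d=d_\rho(\pi)$ times. With Lemma 6.3 this gives
$$\mathrm{Hom}(\omega_{m,n},\pi\otimes\sigma)\hookrightarrow\mathrm{Hom}(\omega_{m-d,n-d},\pi_\rho\otimes\sigma[\rho^d]).$$
Hence $d_\rho(\sigma)\geq d_\rho(\pi)$. By symmetry the two are equal, and then $\sigma[\rho^d]=\sigma_\rho$. ∎

## 7. A proof of the main theorem

We first prove the following statement by induction on $m+n$.

$(\ast)$ *If $\mathrm{mult}(\pi,\sigma)\neq0$, then $\mathrm{mult}(\pi,\sigma)=1$, and each of $\pi,\sigma$ determines the other.*

By symmetry we may assume $s=m-n\geq0$. There are two cases.

Suppose that $\pi$ has no exponent $|\cdot|^{-s-t+1/2}$ with $t\geq1$. Irreducible representations of $G'$ are self-dual. So for every $\pi_1\in\mathrm{Irr}\,G$, the identity (6.1) and Proposition 5.3 give
$$\sum_{\sigma_1\in\mathrm{Irr}\,G'}\mathrm{mult}(\pi,\sigma_1)\,\mathrm{mult}(\pi_1,\sigma_1)\le\dim\mathrm{Hom}(R_{2m}(n,\epsilon),\pi\otimes\pi_1)\le\dim\mathrm{Hom}(I_{2m}(s),\pi\otimes\pi_1).$$
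By Lemma 6.2(1), the right side is at most 1 for $\pi_1\cong\pi$, and it is 0 otherwise. This proves $(\ast)$.

Suppose that $\pi$ has an exponent $\rho=|\cdot|^{-s-t+1/2}$ with $t\geq1$. This $\rho$ satisfies the hypotheses of Lemma 6.4. So $d_\rho(\sigma)=d_\rho(\pi)\geq1$, and by induction
$$\mathrm{mult}(\pi,\sigma)\le\mathrm{mult}(\pi_\rho,\sigma_\rho)=1 .$$
Lemma 6.4 applies with the same $\rho$ to any other partner of $\pi$ or of $\sigma$. By induction, each of $\pi_\rho,\sigma_\rho$ determines the other. By Lemma 6.3, they determine $\pi$ and $\sigma$. This proves $(\ast)$.

It remains to show that $\Theta(\pi)$ has finite length, which we do by induction on $n$. Let $k\geq1$, and apply Proposition 4.2 with $W$ and $W'$ exchanged. It shows that $\mathrm{Jac}_k\Theta(\pi)$ has a finite filtration whose pieces are quotients of representations
$$(\chi\times\tau)\otimes(\omega_{m-j,n-k}\otimes\pi_1)_{G_{m-j}} .$$
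Here $\chi$ is a character of $\mathrm{GL}_{k-j}$. The representation $\tau\otimes\pi_1$ is an irreducible constituent of $\mathrm{Jac}_j\pi^\vee$, up to replacing $\tau$ by its dual. These representations have finite length by induction.

Now $\Theta(\pi)$ is the direct sum of its cuspidal part and its non-cuspidal part. The latter has finite length, because each of its non-zero subquotients has a non-zero $\mathrm{Jac}_k$ for some $k\ge1$. The former is semisimple, because $G'$ has trivial center. So it has length at most 1 by $(\ast)$. This completes the proof of Theorem 1.2. ∎

## 8. Lifting to the two towers

By Theorem 1.2, Proposition 2.3 and (6.1), we have
$$\Theta_{W_n^\epsilon}(\pi)\neq0\iff\mathrm{Hom}_{G\times G}(R_{2m}(n,\epsilon),\pi\otimes\pi)\neq0.\tag{8.1}$$

*Proof of Theorem 1.3.* Let $j\geq0$ and $\epsilon=\pm$. Theorem 5.5 and Proposition 5.3 give an exact sequence
$$0\to R_{2m}(m+j,\epsilon)\to I_{2m}(j)\to R_{2m}(m-j,-\epsilon)\to0.\tag{8.2}$$
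By Lemma 6.2(2), one of the two outer terms maps non-trivially to $\pi\otimes\pi$. So whenever $n_1+n_2=2m$, the representation $\pi$ has a non-zero lift to $W_{n_1}^+$ or to $W_{n_2}^-$. Taking $n_2=0$ shows that $n^+(\pi)$ is finite. Taking $n_1=n^+(\pi)-1$ gives
$$n^+(\pi)+n^-(\pi)\le2m+1 .$$

Suppose that the inequality is strict. Then $\pi$ has non-zero lifts to both $W_{n_1}^+$ and $W_{n_2}^-$ for some $n_1+n_2=2m$. In particular $m\geq1$. Since $\pi$ is self-dual, the representation
$$\omega_{W,W_{2m}^-}=\omega_{W,W_{n_1}^+}\otimes\omega_{W,W_{n_2}^-}$$
has a non-zero $G$-invariant functional. By (8.1), $R_{2m}(2m,-)$ has a non-zero $G\times G$-invariant functional.

Take $j=m$ and $\epsilon=-$ in (8.2). The quotient is then the trivial representation $\mathbf 1$. The group $G\times G$ is generated by involutions, so $\mathrm{Ext}^1_{G\times G}(\mathbf 1,\mathbf 1)=0$. Hence the functional extends to $I_{2m}(m)$, and
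$$\dim\mathrm{Hom}_{G\times G}(I_{2m}(m),\mathbf 1)\geq2 .$$
But the only possible exponent of the trivial representation of $G$ is $|\cdot|^{-m+1/2}$. This contradicts Lemma 6.2(1). ∎

*Proof of Theorem 1.4.* By Theorem 1.3, exactly one of $n^\pm(\pi)$ is at most $m$. So $\theta$ is well defined. It is an involution because $\omega_{W,W'}=\omega_{W',W}$.

By Lemma 6.4, if $\rho^2\ne1$ and $\rho\neq|\cdot|^{1/2}$, then
$$d_\rho(\theta(\pi))=d_\rho(\pi),\qquad\theta(\pi)_\rho=\theta(\pi_\rho).$$
For the trivial representation of the split group, take $\rho=|\cdot|^{-m+1/2}$. Induction from $m=0$ and Lemma 6.3 show that it is fixed by $\theta$.

For $m\geq2$, the Steinberg representations satisfy $\mathrm{Jac}_1\mathrm{St}_m^\pm=|\cdot|^{m-1/2}\otimes\mathrm{St}_{m-1}^\pm$. So the same argument reduces the last assertion to $m=1$. There $\mathrm{St}_1^-$ is the trivial representation of a compact group, and its lift to $W_1^+$ is $R_1(1,-)$. By Theorem 5.5, this is the kernel of $I_1(\frac12)\to\mathbf 1$, which is $\mathrm{St}_1^+$. ∎

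## 9. The global lifting

Let $K$ be a global field of characteristic 2, and fix a non-square $t\in K$. Put $\psi_v(a)=(-1)^{\mathrm{tr}\,\mathrm{Res}_v(a\,dt)}$. Each $\psi_v$ is non-trivial and kills squares, and $\psi=\prod\psi_v$ is trivial on $K$.

A *space over $K$* is a symplectic space with a quadratic form $q$ as before, given modulo squares of linear forms. Forms in five variables over $K$ are isotropic. So the spaces of a given rank $m\geq1$ are classified by quaternion algebras, as in Section 2. In particular, such a space is determined by its local signs. We write $[G]=G(K)\backslash G(\mathbb A)$.

Let $W,W'$ be spaces over $K$, and fix $q$ and $q'$. For almost all $v$, the standard lattice in $W_v\otimes W'_v$ is a subgroup of $H_v$, and it fixes a unique line $\mathbb C\varphi_v^0$. This subgroup is preserved by $\mathrm{Sp}(W)(\mathcal O_v)$, which is perfect for almost all $v$ and then fixes $\varphi_v^0$. It follows that $\chi_{q',v}$ is unramified. Hence $G(\mathcal O_v)$ fixes $\varphi_v^0$, and likewise $G'(\mathcal O_v)$. So $\omega=\otimes_v\omega_v$ is a representation of $G(\mathbb A)\times G'(\mathbb A)$.

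Up to a scalar, $\omega$ has a unique functional $\vartheta$ invariant under the subgroup $(W\otimes W')(K)$ of the adelic Heisenberg group [W]. In the model (3.3) with $W_0=0$, it is summation over the rational points. The perfect group $\mathrm{Sp}(W)(K)$ preserves this subgroup, so it fixes $\vartheta$. Looking at $\mathrm{GL}(X)(K)$, we see that $\prod_v\chi_{q',v}$ is trivial on $K^\times$. Hence $\vartheta$ is invariant under $G(K)$, and likewise under $G'(K)$.

Put $\theta_\varphi(g,h)=\vartheta(\omega(g,h)\varphi)$. The *global theta lift* of a cuspidal representation $\pi$ is the span of the functions
$$h\mapsto\int_{[G]}\theta_\varphi(g,h)\,\xi(g)\,dg\qquad(\xi\in\pi).$$
The integrals converge because cusp forms have compact support [H].

From now on $W$ has rank $m\geq1$. By Theorem 5.5, the global degenerate principal series $I_{2m}(0)$ of $G^\square(\mathbb A)$ is the direct sum of the irreducible representations
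$$\Pi_\epsilon=\otimes_vR_{2m}(m,\epsilon_v).$$
Here $\epsilon_v=+$ for almost all $v$, since $f_{\varphi_v^0}$ is the spherical vector for almost all $v$.

**Lemma 9.1.** *Up to a scalar, there is at most one $G^\square(\mathbb A)$-map $\mathcal A$ from $\Pi_\epsilon$ to the smooth functions on $[G^\square]$. If $\mathcal A\neq0$, there is a space of rank $m$ over $K$ with local signs $\epsilon_v$.*

*Proof.* The characters of $[N_{2m}]$ are indexed by $\gamma\in K^{m(2m-1)}\times(K/K^2)^{2m}$. This follows from the identity $\psi(ta^2)=\psi(a)$, which is given by the Cartier operator. Such a $\gamma$ is an alternating form on $K^{2m}$ together with a quadratic refinement modulo squares. If the alternating form is non-degenerate, then $\gamma$ is a space of rank $m$.

For non-degenerate $\gamma$, the local fiber $\mu_{2m}^{-1}(\gamma)$ is one free $G'_v$-orbit if $\gamma_v$ has sign $\epsilon_v$. Otherwise it is empty. So the $\gamma$-th Fourier coefficient of $\mathcal A$ vanishes unless $\gamma$ has signs $\epsilon_v$. In that case it lies in a one-dimensional space of functionals on $\Pi_\epsilon$. All such $\gamma$ are conjugate under $\mathrm{GL}_{2m}(K)$. So it suffices to show that $\mathcal A=0$ if all its non-degenerate coefficients vanish.

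Fix a place $v$. Take a non-zero pure tensor $f\in\Pi_\epsilon$ with $f_v=f_{\varphi}$, where $\varphi$ is supported on the tuples that are bases. The degenerate coefficients of $\mathcal A(f)$ vanish at every $g$ with $g_v=1$. So $\mathcal A(f)(g)=0$ for such $g$. Since $G^\square(K)$ is dense in $G^\square(K_v)$, we get $\mathcal A(f)=0$. By irreducibility, $\mathcal A=0$. ∎

**Lemma 9.2.** *Let $W'$ be a space of rank $m$ over $K$, with signs $\epsilon_v$. There is an endomorphism $\mathfrak z$ of $\omega_{W\oplus W,W'}$ with the following properties. The function $\theta_{\mathfrak z\varphi}(g,\cdot)$ has compact support on $[G']$, locally uniformly in $g$. The integral*
$$\mathcal I(\varphi)(g)=\int_{[G']}\theta_{\mathfrak z\varphi}(g,h)\,dh$$
*defines a non-zero $G^\square(\mathbb A)$-map on $\Pi_\epsilon$.*

*Proof.* If $W'$ is anisotropic, $[G']$ is compact and we take $\mathfrak z=1$. Otherwise, choose a place $v$ where $W'$ is split, and let $q_v$ be the cardinality of the residue field. Let $\mathfrak z$ be the element of the Bernstein center of $G'(K_v)$ that is zero off the Iwahori block and equals
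$$c\prod_{i=1}^m\big(X_i+X_i^{-1}-q_v^{m+1/2}-q_v^{-m-1/2}\big)$$
on it. The trivial representation has $X_i=q_v^{i-1/2}$, so we can choose $c$ so that $\mathfrak z$ acts on it by 1.

Use the mixed model attached to an isotropic line of $W'$, in which the variable $u$ runs over $W\oplus W$. By Proposition 4.2, evaluation at $u=0$ factors through a representation of $G'(K_v)$ induced from $|\cdot|^{m+1/2}\otimes\omega_{2m,m-1}$. This representation is killed by $\mathfrak z$. So only rational $u\neq0$ contribute to $\theta_{\mathfrak z\varphi}$.

By reduction theory [H], outside a compact subset of $[G']$ we can write $h=p\kappa$. Here $\kappa$ lies in a fixed compact set, and $p$ stabilizes the line and acts on it by an idele $a$ with $|a|$ as large as we like. The term indexed by $u$ vanishes unless $au$ lies in a fixed compact set. For rational $u\neq0$, this bounds $|a|$ by the product formula. So the support is compact.

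The operator $\mathfrak z$ commutes with both adelic groups. So $\mathcal I$ is $G^\square(\mathbb A)$-equivariant and factors through $\Pi_\epsilon$. Let $u_0$ be a basis of $W'$. The Fourier coefficient of $\mathcal I(\varphi)$ at $\gamma=\mu_{2m}(u_0)$ unfolds to
$$\int_{G'(\mathbb A)}(\mathfrak z\varphi)(h^{-1}u_0)\,dh=\int_{G'(\mathbb A)}\varphi(h^{-1}u_0)\,dh .$$
This is non-zero for suitable $\varphi$. ∎

*Proof of Theorem 1.5.* Let $E(s,f)$ be the Eisenstein series on $G^\square$ attached to a holomorphic section $f_s$ of $I_{2m}(s)$. It is holomorphic on the unitary axis [MW]. For $\xi_1,\xi_2\in\pi$, put
$$Z(s)=\int_{[G\times G]}E(s,f)(g_1,g_2)\,\xi_1(g_1)\overline{\xi_2(g_2)}\,dg_1\,dg_2 .$$
The rational orbits of $G\times G$ are as in the proof of Lemma 6.2. Apart from the open orbit, the stabilizers contain the unipotent radical of a proper parabolic subgroup as a normal subgroup. So these orbits contribute nothing, by cuspidality. As in [GPR], for $\mathrm{Re}\,s\gg0$ we get
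$$Z(s)=\int_{G(\mathbb A)}f_s(g,1)\,\langle\pi(g)\xi_1,\xi_2\rangle\,dg .$$

For $v\in S$, choose $f_{s,v}$ to be supported in the open orbit, in a small neighborhood of the identity. The local integral can then be made a non-zero constant.

For $v\notin S$, take spherical data. Let $\lambda=(\lambda_1\geq\dots\geq\lambda_m\geq0)$ and $|\lambda|=\sum\lambda_i$. The Plücker vector of the graph of $\varpi_v^\lambda$ has norm $q_v^{|\lambda|}$. So $f_{s,v}(\varpi_v^\lambda,1)=q_v^{-|\lambda|(s+m)}$, and the local integral is $\sum_\lambda q_v^{-|\lambda|(s+m)}\,T_\lambda(\pi_v)$. Here $T_\lambda(\pi_v)$ is the eigenvalue of the double coset of $\varpi_v^\lambda$.

This is the series that occurs in the usual doubling integral for $\mathrm{SO}(2m+1)$. By [GPR] and [LR],
$$\sum_\lambda q_v^{-|\lambda|(s+m)}\,T_\lambda(\pi_v)=\frac{L(s+\frac12,\pi_v)}{\prod_{i=1}^m\zeta_v(2s+2i)} .$$
That identity is proved over $p$-adic fields. By Macdonald's formula, each $T_\lambda$ is a universal Laurent polynomial in $q_v^{1/2}$ and the Satake parameters. So it holds over $K_v$ as well.

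Thus $Z(s)$ is a non-zero multiple of $L^S(s+\frac12,\pi)/\prod_i\zeta^S(2s+2i)$. This shows that $L^S(s,\pi)$ is holomorphic at $\frac12$. By hypothesis, $Z(0)\neq0$.

It follows that for some $\epsilon$ and some $f\in\Pi_\epsilon$, the function $E(0,f)$ pairs non-trivially with $\xi_1\otimes\bar\xi_2$. By (8.1) and Theorem 1.4, $\theta(\pi_v)$ is a representation of $G(W_m^{\epsilon_v})$ for every $v$. By Lemma 9.1, there is a space $W'$ over $K$ with these signs, and it is unique. By Lemmas 9.1 and 9.2, the restriction of $E(0,\cdot)$ to $\Pi_\epsilon$ is a multiple of $\mathcal I$. So for some $\varphi$,
$$\int_{[G']}\int_{[G\times G]}\theta_{\mathfrak z\varphi}\big((g_1,g_2),h\big)\,\xi_1(g_1)\overline{\xi_2(g_2)}\,dg_1\,dg_2\,dh\neq0 .$$
By Proposition 3.4 and the uniqueness of $\vartheta$, the kernel is a finite sum of products $\theta_{\varphi_1}(g_1,h)\,\theta_{\varphi_2}(g_2,h)$. Hence the global theta lift of $\pi$ to $G(W')$ is non-zero. ∎
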